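\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathbb V}
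\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Superrigidity over the moduli stack of curves]{Superrigidity for families with level structure over the moduli stack of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Farb proved that the period map is the only non-constant holomorphic map from $\M_g$ to $\A_h$ when $g\geq 3$ and $h\leq g$. We show that a level structure on the target removes the need for any bound on dimension or weight. Let $g\geq 3$ and let $N$ be a positive integer not dividing $8$. If a smooth projective family over the moduli stack $\M_{g,n}[\ell]$ of curves with level $\ell$ structure has constant cohomology modulo $N$, then its rational cohomology is built from the first cohomology of the universal curve by tensor operations. In particular, this classifies the holomorphic maps $\M_{g,n}[\ell]\to\A_h[N]$ for all $h$. We prove a similar result for nilpotent level structures, and deduce a criterion for a local system to extend over the curves of compact type.
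\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textbf{Background and aim.} Building on work of Charney and Lee (\cite{CL}), Ørsnes Jansen identified the constructible sheaves on the moduli stack of stable curves with the representations of an explicit category (\cite{OJ}). One would like to know which of these representations occur in algebraic geometry. The question is already difficult on the open stratum and its finite covers, where it asks which representations of finite index subgroups of the mapping class group arise as the monodromy of a family of varieties (see \cite{LittSurvey}). The basic examples are the \emph{symplectic} local systems, the summands of sums of tensor powers of the first cohomology of the universal curve. Prym varieties provide others.

To our knowledge, the existing classification results all bound the rank in terms of the genus. Korkmaz classified the representations of the mapping class group of dimension at most $2g$ (\cite{Korkmaz}), and Kaufmann, Salter, Zhang and Zhong reached dimension $3g-3$ (\cite{KSZZ}; see also \cite{Brevidelli}). Farb used the first of these results to determine the holomorphic maps $\M_{g,n}\to\A_h$ for $h\leq g$, and he raised the problem of classifying such maps on finite covers (\cite{Farb}). Serván proved the uniqueness of the Prym map for $h\leq g-1$ (\cite{Servan}); for recent work in this direction see \cite{Zhong, Morris}.

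The aim of this paper is to give a classification which holds in every rank and every weight. We ask instead that the family carries a level structure, or merely that its monodromy modulo $N$ comes from the symplectic group. We show that the rational monodromy must then come from the symplectic group as well.

\medskip

\textbf{Homotheties.} Our method is due to Litt. He proved that for a normal variety $X$ in characteristic zero and a prime $p$ there is an exponent $e$, independent of the rank, such that a semisimple local system of geometric origin on $X$ which is trivial modulo $p^e$ is trivial (\cite{Litt1}; see also \cite{Litt2}). The proof uses a Galois element which acts by scalars on the graded pieces of the group algebra of $\pi_1(X)$, as provided by a theorem of Bogomolov (\cite{Bogomolov}), together with an estimate of the denominators needed to diagonalise it.

For $X=\M_{g,n}[\ell]$, the exponent $e$ is unbounded as $\ell$ varies, because the universal Jacobian itself has a level $\ell$ structure. So that theorem does not apply in the range where interesting families exist. Our observation is that the method can be applied to the Torelli group instead. This subgroup has infinite index, but its closure is normal in the arithmetic fundamental group of $\M_{g,n}$, and Johnson's calculation of its abelianisation shows that it admits a homothety of the best possible kind. The resulting bound is independent of $g$, $n$ and $\ell$. By working with traces, we obtain a short and self-contained form of Litt's argument, which also applies to the terms of the lower central series.

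\medskip

\textbf{Main results.} Write $\V_\lambda$ for the irreducible symplectic local system indexed by a partition $\lambda$, with its usual variation of Hodge structure.

\begin{theorem*}[\ref{main}]
Let $g\geq 3$, $n\geq 0$ and $\ell\geq 1$, and let $f\colon X\to\M_{g,n}[\ell]$ be a smooth projective morphism. Suppose that $R^kf_*(\Z/N)$ is constant for some $N$ not dividing $8$. Then there are constant Hodge structures $W_\lambda$ and an isomorphism of variations of Hodge structure
\[
R^kf_*\Q\ \cong\ \bigoplus_\lambda \V_\lambda\otimes W_\lambda .
\]
If we only assume that the Torelli group acts trivially on $R^kf_*(\Z/N)$, then the same holds after replacing $\ell$ by a multiple.
\end{theorem*}

In weight one, this determines all maps between the fine moduli spaces.

\begin{corollary*}[\ref{abelian schemes}]
Let $g\geq 3$, $\ell\geq 3$ and $N\nmid 8$. For every $h$, every holomorphic map $\M_{g,n}[\ell]\to\A_h[N]$ factors through the period map $\M_{g,n}[\ell]\to\A_g[\ell]$. The corresponding abelian scheme is isogenous to the product of a power of the universal Jacobian and a constant abelian variety.
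\end{corollary*}

Both statements fail for $N=2$, because of Prym varieties (Example \ref{Prym}).

Let $\I$ be the Torelli group and $\gamma_c\I$ the $c$-th term of its lower central series. A finite cover of $\M_g$ has \emph{nilpotent level of class $c$} if its fundamental group contains $\gamma_c\I$. This includes the non-abelian level structures defined by finite nilpotent characteristic quotients of the surface group of class at most $c$.

\begin{theorem*}[\ref{nilpotent main}]
Let $c\geq 2$ and $g\geq 8c-4$. There is a positive integer $N_0=N_0(g,c)$ with the following property. Let $f$ be a smooth projective family over a finite cover of $\M_g$ with nilpotent level of class $c$. If $\gamma_c\I$ acts trivially on $R^kf_*(\Z/N)$ for some $N\nmid N_0$, then $R^kf_*\Q$ becomes symplectic on a further finite cover.
\end{theorem*}

For $c=2$, the hypothesis follows from a local condition along the boundary of the moduli stack of stable curves. Let $\M_g^{\mathrm{ct}}$ denote the union of the strata whose dual graph is a tree.

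\begin{corollary*}[\ref{compact type}]
Let $g\geq 12$, let $Y\to\M_g^{\mathrm{ct}}$ be a connected finite étale cover, and let $f$ be a smooth projective family over the preimage of $\M_g$ in $Y$. If $R^kf_*(\Z/N)$ extends to a local system on $Y$ for a single $N\nmid N_0(g,2)$, then so does $R^kf_*\Q$, and the latter becomes symplectic on a finite cover.
\end{corollary*}

\begin{remark*}
These results fall short of a classification of all families over finite covers of $\M_g$. Every family acquires a level structure on some finite cover, but that cover will in general be deeper than the ones allowed above. We also do not decide the cases $N=4$ and $N=8$ of the first theorem. Finally, our proof uses the Galois action, so it does not apply to arbitrary representations of the mapping class group.
\end{remark*}

\medskip

\textbf{Outline of paper.} Section 2 collects the known results that we use. In Section 3, we construct the homothety of the Torelli group. In Section 4, we prove that an arithmetic representation which is sufficiently close to the identity on the Torelli group, or on a term of its lower central series, is unipotent on that subgroup. In Section 5, we deduce the results stated above and show that the congruence condition cannot be weakened much.

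\medskip

\textbf{Notation and conventions.} Stacks are over $\C$ unless a base field is indicated. Throughout, $g\geq 3$. For a prime $p$, we let $v$ be the valuation on $\overline{\Q}_p$ with $v(p)=1$. The lower central series is indexed by $\gamma_1G=G$ and $\gamma_{j+1}G=[\gamma_jG,G]$. A hat denotes profinite completion.

\section{Level structures and the Torelli group}

We fix notation and state the results from the literature on which the proof depends. Nothing in this section is new.

\subsection{Covers and symplectic local systems}

Let $S$ be a closed oriented surface of genus $g$ with marked points $x_1,\ldots,x_n$. Let $\Gamma=\Gamma_{g,n}$ be the mapping class group fixing the marked points, and put $H=H_1(S;\Z)$. The \emph{Torelli group} $\I=\I_{g,n}$ is the kernel of the surjection $\Gamma\to\Sp(H)$, and $\Gamma[\ell]$ is the kernel of the action on $H/\ell H$. A finite index subgroup $\Lambda\subseteq\Gamma$ corresponds to a connected finite étale cover $\M(\Lambda)\to\M_{g,n}$, and $\M_{g,n}[\ell]=\M(\Gamma[\ell])$.

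\begin{definition}
A rational local system on $\M(\Lambda)$ is \emph{symplectic} if its monodromy is the composite of $\Lambda\to\Sp(H)$ with an algebraic representation of $\Sp_{2g}$ over $\Q$.
\end{definition}

The irreducible symplectic local systems $\V_\lambda$ are indexed by the partitions $\lambda$ with at most $g$ parts, and they are absolutely irreducible. We realise $\V_\lambda$ in the $|\lambda|$-th tensor power of the first cohomology $\V_{(1)}$ of the universal curve. It is then a variation of Hodge structure of weight $|\lambda|$, in which the types $(|\lambda|,0)$ and $(0,|\lambda|)$ both occur.

\begin{theorem}[{Mennicke \cite{Mennicke}; Bass--Milnor--Serre \cite{BMS}}]\label{Sp}\
\begin{enumerate}
\item Every finite index subgroup of $\Sp(H)$ contains a principal congruence subgroup. The principal congruence subgroup of level $\ell$ is generated by $\ell$-th powers of transvections.
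\item Every homomorphism from a finite index subgroup of $\Sp(H)$ to $\GL_d(\Q)$ agrees on a smaller finite index subgroup with an algebraic representation of $\Sp_{2g}$ over $\Q$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{Deligne \cite[\S 4]{Deligne}}]\label{Hodge}
Let $f\colon X\to B$ be a smooth projective morphism to a smooth connected variety.
\begin{enumerate}
\item The monodromy representation of $R^kf_*\Q$ is semisimple, and the identity component of the Zariski closure of its image is a semisimple group.
\item The monodromy invariants form a constant sub-Hodge structure of $R^kf_*\Q$.
\end{enumerate}
Moreover, taking first homology is an equivalence from abelian schemes over $B$ to polarisable integral variations of Hodge structure of type $\{(-1,0),(0,-1)\}$.
\end{theorem}

Parts 1 and 2 also hold over $\M(\Lambda)$, since this stack has a finite Galois étale cover which is a variety. We will use the following classical fact several times.

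\begin{observation}\label{Minkowski}
Let $N\geq 3$ and let $u\in\GL_d(\Z)$ be congruent to $1$ modulo $N$. If a root of unity $\xi$ is an eigenvalue of $u$, then $\xi=1$. Indeed, $(\xi-1)/N$ is an algebraic integer all of whose conjugates have absolute value less than $1$. In particular, if $u$ has finite order, then $u=1$.
\end{observation}

\subsection{The Torelli group}

Let $\pi=\pi_1(S)$, and put $Z=\gamma_2\pi/\gamma_3\pi$. This is the quotient of $\bigwedge^2H$ by the class of the intersection form. The automorphisms of $\pi/\gamma_3\pi$ which are trivial on $H$ form the group $\Hom(H,Z)$, and the inner automorphisms give an embedding $H\hookrightarrow\Hom(H,Z)$. The outer action of $\I$ on $\pi$ and its actions on the groups $\pi_1(S,x_i)$ therefore define the \emph{Johnson homomorphism}
\[
\tau\colon H_1(\I;\Z)\longrightarrow J:=\bigl(\Hom(H,Z)/H\bigr)\oplus\Hom(H,Z)^{\oplus n}.
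\]

\begin{theorem}[Johnson]\label{Johnson}
The group $H_1(\I;\Z)$ is finitely generated, and the kernel of $\tau$ is killed by $2$.
\end{theorem}
\begin{proof}
For $n=0$, this is proved in \cite{Johnson}. In general, the kernel of the surjection $\I_{g,n}\to\I_{g,0}$ is the pure braid group of $S$ on $n$ strands, whose abelianisation is $H^{\oplus n}$. So we have an exact sequence
\[
H^{\oplus n}\longrightarrow H_1(\I_{g,n};\Z)\longrightarrow H_1(\I_{g,0};\Z)\longrightarrow 0,
\]
which gives finite generation. A pure braid acts on $\pi_1(S,x_i)$ as conjugation by its $i$-th strand, so the composite $H^{\oplus n}\to J$ is injective. If $\tau(y)=0$, then $2y$ comes from $H^{\oplus n}$ by the case $n=0$, and hence $2y=0$.
\end{proof}

The next result is only needed for nilpotent levels.

\begin{theorem}[Ershov--He \cite{EH}]\label{ErshovHe}
Let $n=0$, $c\geq 2$ and $g\geq 8c-4$. Then the group $\I/[\gamma_c\I,\gamma_c\I]$ is nilpotent.
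\end{theorem}

\section{A homothety of the Torelli group}

In this section, we introduce the Galois action and single out the automorphism that drives the proof. We fix a prime $p$.

\subsection{Arithmetic representations}

Let $\Pi$ be the étale fundamental group of the stack $\M_{g,n/\Q}$, based at a complex point. There is an exact sequence (see \cite{Oda, HM})
\[
1\longrightarrow\widehat{\Gamma}\longrightarrow\Pi\longrightarrow\Gal(\overline{\Q}/\Q)\longrightarrow 1 .
\]
The universal curve over $\Q$ gives an outer action of $\Pi$ on $\widehat{\pi}$, and its $i$-th section lifts this to an action on the completion of $\pi_1(S,x_i)$. These extend the topological actions of $\Gamma$. On the abelianisation we obtain a homomorphism
\[
\theta\colon\Pi\longrightarrow\GSp(H\otimes\widehat{\Z}),
\]
whose multiplier is the cyclotomic character.

\begin{definition}
Let $\Lambda\subseteq\Gamma$ have finite index, let $O$ be the ring of integers of a finite extension of $\Q_p$, and let $L$ be a finite free $O$-module. A continuous representation $\rho\colon\widehat{\Lambda}\to\GL(L)$ is \emph{arithmetic} if some finite index subgroup of $\Pi$ normalises $\widehat{\Lambda}$ and fixes the character $\tr\rho$.
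\end{definition}

\begin{lemma}\label{geometric is arithmetic}
Let $f\colon X\to\M(\Lambda)$ be smooth and projective with fibre $X_0$. The monodromy representation on $H^k(X_0;\Z_p)/\mathrm{torsion}$ is arithmetic.
\end{lemma}
\begin{proof}
The cover $\M(\Lambda)\to\M_{g,n}$ and the morphism $f$ descend to a finitely generated subfield $F\subset\C$. By smooth proper base change, the representation extends to $\pi_1(\M(\Lambda)_F)$. This group contains $\widehat{\Lambda}$ as a normal subgroup, so it fixes the character. Its image in $\Pi$ has finite index, because it contains $\widehat{\Lambda}$ and because $\Gal(\overline{F}/F)\to\Gal(\overline{\Q}/\Q)$ has open image.
\end{proof}

\subsection{The homothety}

\begin{notation}
For $j\geq 1$, let $G_j$ be the closure of $\gamma_j\I$ in $\widehat{\Gamma}$. Let $A$ be the maximal pro-$p$ quotient of the abelian group $G_1/G_2$.
\end{notation}

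\begin{observation}
The subgroups $G_j$ are normal in $\Pi$. Indeed, $G_1$ is the kernel of the map from $\widehat{\Gamma}$ to the profinite completion of $\Sp(H)$, and this completion is $\Sp(H\otimes\widehat{\Z})$ by Theorem \ref{Sp}. So $G_1=\widehat{\Gamma}\cap\ker\theta$ is normal in $\Pi$, and the $G_j$ form its closed lower central series.
\end{observation}

\begin{construction}\label{sigma}
Let $\alpha$ be a topological generator of $\Z_p^\times$ if $p$ is odd, and let $\alpha=3$ if $p=2$. The map $\Pi\to\GSp(H\otimes\Z_p)$ is surjective, since $\widehat{\Gamma}$ maps onto $\Sp(H\otimes\Z_p)$ and the cyclotomic character of $\Q$ maps onto $\Z_p^\times$. Choose $\sigma\in\Pi$ which acts on $H\otimes\Z_p$ as the scalar $\alpha$. It acts on each $G_j$ by conjugation, and we denote these automorphisms by $\sigma$ as well.
\end{construction}

\begin{proposition}\label{homothety}
The endomorphism $2(\sigma-\alpha)$ of $A$ is zero.
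\end{proposition}
\begin{proof}
Apply the definition of the Johnson homomorphism to the actions of $G_1$ on the pro-$p$ completions of the fundamental groups of $S$. This gives a continuous homomorphism $\tau_p\colon A\to J\otimes\Z_p$. It is $\Pi$-equivariant, because these actions extend to $\Pi$. The element $\sigma$ acts on $H\otimes\Z_p$ by $\alpha$ and on $Z\otimes\Z_p$ by $\alpha^2$, so it acts on $J\otimes\Z_p$ by $\alpha$. It follows that $(\sigma-\alpha)A\subseteq\ker\tau_p$.

Since $H_1(\I;\Z)$ is finitely generated and has dense image in $A$, the map $H_1(\I;\Z)\otimes\Z_p\to A$ is surjective. Its composite with $\tau_p$ is $\tau\otimes\Z_p$, whose kernel is killed by $2$ by Theorem \ref{Johnson} and flatness. Hence $\ker\tau_p$ is killed by $2$.
\end{proof}

\section{A criterion for unipotence}

We now compare two estimates. A polynomial of degree $d$ in $\sigma$ pushes the augmentation ideal $d$ steps down a filtration, where a representation close to the identity is very small. On the other hand, this polynomial is not very small at any root of unity. This strategy is that of \cite{Litt1}.

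\subsection{The two estimates}

Fix $c\geq 1$, and let $R=\Z_p[[G_c]]$ be the completed group algebra.

\begin{construction}
For $j\geq 1$, let $F_j\subseteq R$ be the closed $\Z_p$-span of the products
\[
(y_1-1)\cdots(y_s-1),\qquad s\geq 1,\quad y_i\in G_{j_i},\quad j_i\geq c,\quad j_1+\cdots+j_s\geq j .
\]
This is a decreasing filtration by $\sigma$-stable submodules with $F_iF_j\subseteq F_{i+j}$. The submodule $F_1$ contains $y-1$ for every $y\in G_c$.
\end{construction}

\begin{lemma}\label{filtration}
Let $P_d(T)=\prod_{j=1}^d(T-\alpha^j)$. Then $2^dP_d(\sigma)F_1\subseteq F_{d+1}$ for all $d\geq 1$.
\end{lemma}
\begin{proof}
It suffices to show that $2(\sigma-\alpha^j)$ kills $F_j/F_{j+1}$. Let $j_1+\cdots+j_s=j$ with all $j_i\geq c$. By the identity
\[
yy'-1=(y-1)+(y'-1)+(y-1)(y'-1),
\]
the product $(y_1-1)\cdots(y_s-1)$ defines a continuous multi-additive map
\[
\prod_{i=1}^s G_{j_i}/G_{j_i+1}\longrightarrow F_j/F_{j+1}.
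\]
The images of these maps span a dense submodule. Similarly, the iterated commutator is a continuous multi-additive map $(G_1/G_2)^{j_i}\to G_{j_i}/G_{j_i+1}$ whose image generates a dense subgroup. All of these maps commute with $\sigma$.

As $F_j/F_{j+1}$ is a pro-$p$ group, the composite maps factor through $\sigma$-equivariant $\Z_p$-linear maps $A^{\otimes j}\to F_j/F_{j+1}$, whose images span a dense submodule. On $A$, write $\sigma=\alpha+\eta$, so that $2\eta=0$ by Proposition \ref{homothety}. Every term in the expansion of $\sigma^{\otimes j}-\alpha^j$ has a tensor factor $\eta$, and so it is killed by $2$.
\end{proof}

\begin{notation}
We put
\[
\kappa_p=\frac{p}{(p-1)^2}\quad\text{for odd }p,\qquad\text{and}\qquad\kappa_2=\frac72 .
\]
Note that $\kappa_p<1$ for odd $p$, and that $\kappa_p\to 0$ as $p\to\infty$.
\end{notation}

\begin{lemma}\label{denominators}
For every root of unity $\zeta\in\overline{\Q}_p$, we have
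\[
v\bigl(2^dP_d(\zeta)\bigr)\leq\kappa_pd+O(\log d)\qquad\text{as }d\to\infty .
\]
\end{lemma}
\begin{proof}
Put $\Sigma(d)=\sum_{j=1}^dv(\alpha^j-1)$. If $p$ is odd, then $v(\alpha^j-1)$ is the number of $a\geq 0$ such that $(p-1)p^a$ divides $j$. Hence
\[
\Sigma(d)=\sum_{a\geq 0}\left\lfloor\frac{d}{(p-1)p^a}\right\rfloor\leq\frac{pd}{(p-1)^2}.
\]
If $p=2$, then $v(3^j-1)$ equals $1$ for odd $j$ and $2+v(j)$ for even $j$. Hence
\[
\Sigma(d)=d+2\lfloor d/2\rfloor+\sum_{a\geq 2}\lfloor d/2^a\rfloor\leq \frac{5d}{2}.
\]
In both cases, $\Sigma(d)\leq(\kappa_p-v(2))d$ and $v(\alpha^j-1)\leq 2+v(j)$.

Let $\zeta^m=1$, and choose $i\in\{1,\ldots,d\}$ such that $v(\zeta-\alpha^i)$ is maximal. Since $\zeta-\alpha^i$ divides $1-\alpha^{mi}$, this maximum is at most $2+v(mi)=O(\log d)$. For the other indices $j$, the ultrametric inequality gives
\[
v(\zeta-\alpha^j)\leq v(\alpha^i-\alpha^j)=v(\alpha^{|i-j|}-1).
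\]
Therefore $v(P_d(\zeta))\leq\Sigma(i-1)+\Sigma(d-i)+O(\log d)$, and the claim follows.
\end{proof}

\subsection{The criterion}

For an endomorphism $u$ of a finite free $O$-module $L$, let $v(u)$ be the least valuation of a matrix entry of $u$. We have $v(uu')\geq v(u)+v(u')$. For every $r>0$, the elements $y\in\GL(L)$ with $v(y-1)\geq r$ form a closed subgroup, and
\begin{equation}\label{commutator}
v([y,y']-1)\geq v(y-1)+v(y'-1)\qquad\text{for all }y,y'\in\GL(L).
\end{equation}

\begin{definition}
Let $\rho\colon\widehat{\Lambda}\to\GL(L)$ be a continuous representation and let $B\subseteq\Lambda$ be a subgroup. The \emph{level} of $\rho$ on $B$ is
\[
w_\rho(B)=\inf_{y\in B}v(\rho(y)-1).
\]
We say that $B$ \emph{acts unipotently} if every element of $\rho(B)$ is unipotent.
\end{definition}

\begin{proposition}\label{criterion}
Let $\Lambda\subseteq\Gamma$ be a finite index subgroup containing $\gamma_c\I$, and let $\rho\colon\widehat{\Lambda}\to\GL(L)$ be arithmetic. Suppose that there is a $\mu>\kappa_p$ such that $w_\rho(\gamma_j\I)\geq\mu j$ for all $j\geq c$. Then $\gamma_c\I$ acts unipotently.
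\end{proposition}
\begin{proof}
The restriction of $\rho$ to $G_c$ extends to a continuous ring homomorphism $R\to\End(L)$. Let $\chi\colon R\to O$ be its trace. By the hypothesis and continuity, $v(\rho(y)-1)\geq\mu j$ for all $y\in G_j$ with $j\geq c$. It follows that
\[
v(\chi(z))\geq\mu j\qquad\text{for all }z\in F_j .
\]

Since $\rho$ is arithmetic, there is an $m\geq 1$ with $\chi\circ\sigma^m=\chi$. For each $m$-th root of unity $\zeta\in\overline{\Q}_p$, put
\[
\chi_\zeta=\frac1m\sum_{i=0}^{m-1}\zeta^{-i}\,\chi\circ\sigma^i .
\]
Then $\chi=\sum_\zeta\chi_\zeta$ and $\chi_\zeta\circ\sigma=\zeta\chi_\zeta$. As $F_j$ is $\sigma$-stable, we also have $v(\chi_\zeta(z))\geq\mu j-v(m)$ for $z\in F_j$.

Let $z\in F_1$. By Lemma \ref{filtration}, the element $2^dP_d(\sigma)z$ lies in $F_{d+1}$, and $\chi_\zeta$ sends it to $2^dP_d(\zeta)\chi_\zeta(z)$. Lemma \ref{denominators} now gives
\[
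v(\chi_\zeta(z))\geq\mu(d+1)-v(m)-\kappa_pd-O(\log d).
\]
The right hand side tends to infinity with $d$. Hence $\chi_\zeta(z)=0$ for every $\zeta$, and so $\chi(z)=0$.

Taking $z=y^i-1$, we find that $\tr\rho(y)^i=\operatorname{rank}L$ for all $y\in G_c$ and all $i\geq 1$. By Newton's identities, $\rho(y)$ is unipotent.
\end{proof}

It remains to deduce linear growth of the level from a single congruence. For the Torelli group itself this is immediate.

\begin{theorem}\label{Torelli unipotent}
Let $\Lambda\subseteq\Gamma$ be a finite index subgroup containing $\I$, and let $\rho$ be an arithmetic representation of $\widehat{\Lambda}$. If $w_\rho(\I)>\kappa_p$, then $\I$ acts unipotently.
\end{theorem}
\begin{proof}
By (\ref{commutator}), we have $w_\rho(\gamma_j\I)\geq j\,w_\rho(\I)$. So Proposition \ref{criterion} applies with $c=1$.
\end{proof}

For $c\geq 2$, the Torelli group need not act through a pro-$p$ group, and it need not even be contained in $\Lambda$. Here the growth comes from the theorem of Ershov and He.

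\begin{notation}\label{t}
Let $n=0$, $c\geq 2$ and $g\geq 8c-4$. By Theorem \ref{ErshovHe}, we may fix an integer $t=t(g,c)\geq 2c$ such that $\gamma_t\I\subseteq[\gamma_c\I,\gamma_c\I]$.
\end{notation}

\begin{theorem}\label{nilpotent unipotent}
In the situation of Notation \ref{t}, let $\Lambda\subseteq\Gamma$ be a finite index subgroup containing $\gamma_c\I$, and let $\rho$ be an arithmetic representation of $\widehat{\Lambda}$. If $w_\rho(\gamma_c\I)>2t\kappa_p$, then $\gamma_c\I$ acts unipotently.
\end{theorem}
\begin{proof}
For normal subgroups $B$ and $B'$ of $\I$, the three subgroups lemma gives
\[
[[B,B'],\I]\subseteq[[B,\I],B']\cdot[B,[B',\I]].
\]
By induction on $i\geq 0$, it follows that
\begin{equation}\label{distribution}
\gamma_{t+i}\I\ \subseteq\prod_{a+b=i}[\gamma_{c+a}\I,\gamma_{c+b}\I],
\end{equation}
where $a$ and $b$ are non-negative.

Choose a real number $r$ with $2t\kappa_p<r\leq w_\rho(\gamma_c\I)$, and write $w(j)=w_\rho(\gamma_j\I)$. We claim that
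\[
w(j)\geq\frac{r\,(j+t-2c)}{2t}\qquad\text{for all }j\geq c .
\]
For $c\leq j<t$, this holds because $w(j)\geq r$. For $j=t+i$, all the indices on the right hand side of (\ref{distribution}) are smaller than $j$. So (\ref{commutator}) and induction on $j$ give
\[
w(j)\geq\min_{a+b=i}\bigl(w(c+a)+w(c+b)\bigr)\geq\frac{r\,(i+2t-2c)}{2t}=\frac{r\,(j+t-2c)}{2t}.
\]
This proves the claim. Since $t\geq 2c$, Proposition \ref{criterion} applies with $\mu=r/2t$.
\end{proof}

\section{Determining the families}

We can now prove the results of the introduction. The criteria of the previous section take care of the Torelli group, after which superrigidity for the symplectic group finishes the classification.

\subsection{The cohomology of a family}

Let $f\colon X\to\M(\Lambda)$ be smooth and projective with fibre $X_0$. We write $L_\Z=H^k(X_0;\Z)/\mathrm{torsion}$, and we let $\rho\colon\Lambda\to\GL(L_\Z)$ be the monodromy.

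\begin{observation}\label{reductions}
Let $B$ be a normal subgroup of $\Lambda$.
\begin{enumerate}
\item If $B$ acts trivially on $H^k(X_0;\Z/N)$, then it acts trivially on the subquotient $L_\Z/NL_\Z$. So the representation $L_\Z\otimes\Z_p$, which is arithmetic by Lemma \ref{geometric is arithmetic}, has level at least $v(N)$ on $B$.
\item If $B$ acts unipotently, then it acts trivially. Indeed, by Kolchin's theorem it has a non-zero fixed vector in every irreducible summand of $L_\Z\otimes\Q$. The fixed vectors form a subrepresentation, and $L_\Z\otimes\Q$ is semisimple by Theorem \ref{Hodge}.
\end{enumerate}
\end{observation}

\begin{theorem}\label{main}
Let $f\colon X\to\M_{g,n}[\ell]$ be smooth and projective, and let $N$ be a positive integer not dividing $8$.
\begin{enumerate}
\item If $\I$ acts trivially on $H^k(X_0;\Z/N)$, then the pullback of $R^kf_*\Q$ to $\M_{g,n}[\ell']$ is symplectic for some multiple $\ell'$ of $\ell$.
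\item If $R^kf_*(\Z/N)$ is constant, then we may take $\ell'=\ell$.
\end{enumerate}
In either case, there are constant Hodge structures $W_\lambda$ such that $R^kf_*\Q\cong\bigoplus_\lambda\V_\lambda\otimes W_\lambda$ as variations of Hodge structure on $\M_{g,n}[\ell']$.
\end{theorem}
\begin{proof}
The integer $N$ is divisible by an odd prime or by $16$, so there is a prime $p$ with $v(N)>\kappa_p$. By Theorem \ref{Torelli unipotent} and Observation \ref{reductions}, the Torelli group acts trivially on $L_\Z$. Thus $\rho$ factors through the principal congruence subgroup of level $\ell$ in $\Sp(H)$. By Theorem \ref{Sp}, there are a multiple $\ell'$ of $\ell$ and an algebraic representation $\varphi$ of $\Sp_{2g}$ on $L_\Z\otimes\Q$ such that $\rho=\varphi$ on $\Gamma[\ell']$. This proves part 1.

For part 2, put $\varepsilon(y)=\varphi(y)^{-1}\rho(y)$ for $y\in\Gamma[\ell]$. Since $\Gamma[\ell']$ is normal, conjugation by $\rho(y)$ and conjugation by $\varphi(y)$ agree on $\varphi(\Gamma[\ell'])$. By Zariski density, $\varepsilon(y)$ commutes with the whole image of $\varphi$. It follows that $\varepsilon$ is a homomorphism, and it has finite image.

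Suppose that $y$ maps to the $\ell$-th power of a transvection. Then $\varphi(y)$ is unipotent, so $\rho(y)$ has the same eigenvalues as $\varepsilon(y)$. These are roots of unity, and $\rho(y)$ is congruent to $1$ modulo $N\geq 3$. By Observation \ref{Minkowski}, they all equal $1$, and hence $\varepsilon(y)=1$. By Theorem \ref{Sp}, such elements $y$ and the Torelli group generate $\Gamma[\ell]$. We conclude that $\rho=\varphi$.

For the final claim, let $W_\lambda$ be the space of morphisms of local systems $\V_\lambda\to R^kf_*\Q$ on $\M_{g,n}[\ell']$. Up to a Tate twist, $\V_\lambda^\vee\otimes R^kf_*\Q$ is a summand of the cohomology of the fibre product of $X$ with copies of the universal curve. So $W_\lambda$ is a constant Hodge structure by Theorem \ref{Hodge}. The evaluation map $\bigoplus_\lambda\V_\lambda\otimes W_\lambda\to R^kf_*\Q$ is a morphism of variations of Hodge structure, and it is an isomorphism of local systems by Schur's lemma.
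\end{proof}

\begin{theorem}\label{nilpotent main}
Let $n=0$, $c\geq 2$ and $g\geq 8c-4$. With $t$ as in Notation \ref{t}, put
\[
N_0(g,c)=\prod_pp^{\lfloor 2t\kappa_p\rfloor}.
\]
Let $\Lambda\subseteq\Gamma$ be a finite index subgroup containing $\gamma_c\I$, and let $f\colon X\to\M(\Lambda)$ be smooth and projective. Suppose that $\gamma_c\I$ acts trivially on $H^k(X_0;\Z/N)$ for some $N\nmid N_0(g,c)$. Then $\Lambda\cap\I$ acts on $H^k(X_0;\Q)$ through a finite group, and $R^kf_*\Q$ becomes symplectic on a finite cover of $\M(\Lambda)$.
\end{theorem}
\begin{proof}
The product is finite because $\kappa_p\to 0$. Since $N\nmid N_0(g,c)$, there is a prime $p$ with $v(N)>2t\kappa_p$. By Theorem \ref{nilpotent unipotent} and Observation \ref{reductions}, the group $\gamma_c\I$ acts trivially on $L_\Z$.

Thus $\rho(\Lambda\cap\I)$ is a nilpotent normal subgroup of $\rho(\Lambda)$. The identity component of its Zariski closure is a connected solvable normal subgroup of the identity component of the Zariski closure of $\rho(\Lambda)$. The latter is semisimple by Theorem \ref{Hodge}, so $\rho(\Lambda\cap\I)$ is finite.

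Let $\Lambda'\subseteq\Lambda$ be the kernel of the action on $L_\Z/3L_\Z$. By Observation \ref{Minkowski}, the group $\Lambda'\cap\I$ acts trivially. So the restriction of $\rho$ to $\Lambda'$ factors through a finite index subgroup of $\Sp(H)$, and part 2 of Theorem \ref{Sp} completes the proof.
\end{proof}

\subsection{Consequences}

For $N\geq 3$, let $\A_h[N]$ be the quotient of the Siegel upper half space of genus $h$ by the principal congruence subgroup of level $N$. It is the fine moduli space of principally polarised abelian varieties with symplectic level $N$ structure.

\begin{corollary}\label{abelian schemes}
Let $\ell\geq 3$ and $N\nmid 8$.
\begin{enumerate}
\item Every abelian scheme over $\M_{g,n}[\ell]$ with constant $N$-torsion is isogenous to the product of a power of the universal Jacobian and a constant abelian variety.
\item For every $h$, every holomorphic map $\M_{g,n}[\ell]\to\A_h[N]$ is the composite of the period map with a holomorphic map $\A_g[\ell]\to\A_h[N]$.
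\end{enumerate}
\end{corollary}
\begin{proof}
An abelian scheme $f$ over the smooth variety $\M_{g,n}[\ell]$ is projective, so part 2 of Theorem \ref{main} applies with $k=1$. The only Hodge types in $R^1f_*\Q$ are $(1,0)$ and $(0,1)$. This forces $W_\lambda=0$ for $|\lambda|\geq 2$, and it forces $W_{(1)}$ to have type $(0,0)$. We obtain
\begin{equation}\label{weight one}
R^1f_*\Q\ \cong\ (\V_{(1)}\otimes W_{(1)})\oplus W_\emptyset ,
\end{equation}
where $W_\emptyset$ is the first cohomology of an abelian variety. Part 1 now follows from the last statement of Theorem \ref{Hodge}.

A holomorphic map as in part 2 is algebraic by Borel's extension theorem (\cite{Borel}). So it classifies a principally polarised abelian scheme $f$ with level $N$ structure, to which (\ref{weight one}) applies. The right hand side of (\ref{weight one}) is the pullback of a variation of Hodge structure $\mathbb W$ on $\A_g[\ell]$. The period map is surjective on fundamental groups, so the integral lattice, the polarisation form and the level structure all descend to $\mathbb W$.

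The polarisation form is invariant under $\Sp_{2g}$. It is therefore the orthogonal sum of a form on $W_\emptyset$ and of the tensor product of the intersection form with a symmetric form on $W_{(1)}$. Such a form polarises every fibre of $\mathbb W$ as soon as it polarises one. Hence $\mathbb W$ defines a holomorphic map $\A_g[\ell]\to\A_h[N]$, and its composite with the period map is the given map.
\end{proof}

The stack $\M_g^{\mathrm{ct}}$ is obtained from $\M_g$ by adding the boundary divisors which correspond to separating curves. Its fundamental group is therefore $\Gamma/\mathcal K$, where $\mathcal K$ is generated by the Dehn twists about separating curves. Johnson proved that $\mathcal K$ is the kernel of the Johnson homomorphism on $\I$ (\cite{JohnsonII}). In particular, $\gamma_2\I\subseteq\mathcal K\subseteq\I$.

\begin{corollary}\label{compact type}
Let $g\geq 12$, let $Y\to\M_g^{\mathrm{ct}}$ be a connected finite étale cover, and let $f$ be a smooth projective family over the preimage of $\M_g$ in $Y$. Suppose that $R^kf_*(\Z/N)$ extends to a local system on $Y$ for some $N\nmid N_0(g,2)$. Then $R^kf_*\Q$ extends to a local system on $Y$, and it becomes symplectic on a finite cover.
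\end{corollary}
\begin{proof}
The preimage of $\M_g$ is $\M(\Lambda)$ for a subgroup $\Lambda$ containing $\mathcal K$, and a local system extends to $Y$ if and only if $\mathcal K$ acts trivially on it. So Theorem \ref{nilpotent main} applies with $c=2$. It gives the second claim, and it shows that $\rho(\mathcal K)$ is finite. Since $N_0(g,2)$ is even, we have $N\geq 3$, and Observation \ref{Minkowski} shows that $\rho(\mathcal K)$ is trivial.
\end{proof}

\begin{remark}
Under the exodromy equivalence of \cite{OJ}, the direct image to $\overline{\M}_g$ of a local system $V$ on $\M_g$ is the functor which sends a curve system to the invariants in $V$ of the Dehn twists about its curves. Take $Y=\M_g^{\mathrm{ct}}$ in Corollary \ref{compact type}. It says that if the functor attached to $R^kf_*(\Z/N)$ inverts all morphisms between systems of separating curves, then so does the functor attached to $R^kf_*\Q$.
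\end{remark}

We finish by showing that the constant $\kappa_p$ in Theorem \ref{Torelli unipotent} cannot be replaced by anything smaller than $1/(p-1)$. For odd $p$, it is thus optimal up to a factor of $p/(p-1)$.

\begin{example}\label{Prym}
Let $n=1$, let $\xi$ be a primitive $p$-th root of unity, and put $O=\Z_p[\xi]$. A surjection $\psi\colon H\to\langle\xi\rangle$ defines a rank one local system $O_\psi$ on $S$. The group $\Gamma[p]$ acts on
\[
L=H_1(S;O_\psi)/\mathrm{torsion},
\]
which has rank $2g-2$. Rationally, this is an eigenspace of the deck group in the homology of a family of cyclic covers of the universal curve. So it is semisimple, and it is arithmetic by the proof of Lemma \ref{geometric is arithmetic}. By the universal coefficient theorem, $H_1(S;O_\psi)/(1-\xi)$ embeds equivariantly in $H_1(S;\mathbb F_p)$. Hence the level of $L$ on $\I$ is at least $v(1-\xi)=1/(p-1)$.

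Suppose that $\I$ acted unipotently. Then it would act trivially on this eigenspace and on its Galois conjugates. By Theorem \ref{Sp}, a finite index subgroup of $\Gamma[p]$ would act on $L\otimes\Q$ through an algebraic representation of $\Sp_{2g}$, and such a representation of dimension $2g-2$ is trivial. But the image of $\Gamma[p]$ in $\GL(L)$ is infinite (\cite{Looijenga}), a contradiction.

For $p=2$, the lattice $L$ is the Tate module of the Prym variety. We obtain a non-isotrivial abelian scheme of dimension $g-1$ over $\M_{g,1}[4]$ with constant $2$-torsion. So Theorem \ref{main} and Corollary \ref{abelian schemes} fail for $N=2$.
\end{example}

\end{document}
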